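# A proof of Kovrizhkin's conjecture on thick sets and lacunary spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Logvinenko–Sereda inequality for every thick set and every Zygmund lacunary union of unit intervals, as conjectured by Kovrizhkin. Saucedo and Tikhonov had proved it for positive frequencies under a stronger lacunarity condition. Our result holds in $L^p(\mathbb R^d)$ for all $d$ and all $1\le p\le4$, and the constant depends on the spectrum only through its lacunarity parameter. The range $p\le 4$ and the exponential dependence on the scale of thickness are sharp. We also show that every set of positive upper density is a set of uniqueness.

## 1. Introduction

Write $e(s)=e^{2\pi is}$ and $\widehat F(\xi)=\int F(x)e(-x\cdot\xi)\,dx$. The *spectrum* of $F$ is the support of $\widehat F$. All cubes are parallel to the axes.

A measurable set $E\subset\mathbb R^d$ is *$(\Delta,\gamma)$-thick* if $|E\cap Q|\ge\gamma|Q|$ for every cube $Q$ of side $\Delta$. A set $\Lambda\subset\mathbb R^d$ is *$N$-Zygmund* if
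$$
\#\{(\lambda,\mu)\in\Lambda^2:\ \lambda\ne\mu,\ \lambda-\mu\in Q\}\le N\quad\text{for every closed unit cube }Q. \tag{1.1}
$$
Every Zygmund lacunary sequence in the sense of [ST] satisfies (1.1).

**Kovrizhkin's conjecture** (see [K2], [K3], and [ST, Conjecture 1.2]). If $\Lambda\subset\mathbb R$ is Zygmund lacunary and $E$ is thick, then $\|F\|_{L^2(\mathbb R)}\le C\|F\|_{L^2(E)}$ for all $F\in L^2(\mathbb R)$ with spectrum in $\Lambda+[0,1]$.

### Previous results

- For a single interval or cube, the inequality holds if and only if $E$ is thick. This is the Paneah–Logvinenko–Sereda theorem; see [LS], [HJ].
- Kovrizhkin [K1] treated unions of $n$ cubes, with a constant that grows with $n$.
- Nazarov [N] proved the periodic analogue of the conjecture, for Fourier series with Zygmund spectrum.
- Kovrizhkin [K2], [K3] proved the conjecture when $\gamma$ is close to $1$ or the spectral intervals are sufficiently short.
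- Jaye and Mitkovski [JM] treated a large class of sparse spectra in $\mathbb R$, with $E$ replaced by a fixed neighbourhood of a thick set.
- Saucedo and Tikhonov [ST, Theorem 1.4] proved the conjecture for all thick sets under two additional hypotheses. First, $\Lambda\subset\mathbb R_+$. Second, $\Lambda$ is *strong* Zygmund lacunary: for every $L$, a tail of $\Lambda/L$ is Zygmund lacunary with a constant independent of $L$. The constant given by their proof depends on the sequence itself.

To my knowledge, [ST] is the best previous result on the conjecture for arbitrary thick sets.

### New results

**Theorem 1.** For all integers $d,N\ge1$ and all $\gamma\in(0,1]$ there is $A=A(d,N,\gamma)$ with the following property. Let $\Lambda\subset\mathbb R^d$ be $N$-Zygmund, let $E$ be $(\Delta,\gamma)$-thick, and let $1\le p\le4$. Then every $F\in L^p(\mathbb R^d)$ with spectrum in $\Lambda+[0,1]^d$ satisfies
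$$
\|F\|_{L^p(\mathbb R^d)}\le e^{A(1+\Delta)}\|F\|_{L^p(E)}.
$$

The case $d=1$, $p=2$ is the full conjecture, so both additional hypotheses of [ST] are removed. Section 7 shows that the inequality fails for every $p>4$, and that exponential growth in $\Delta$ is necessary. The proof is effective, but we do not optimise the dependence of $A$ on $N$ and $\gamma$.

For uniqueness, much less than thickness suffices.

**Theorem 2.** Let $\Lambda\subset\mathbb R^d$ be $N$-Zygmund, and let $F\in L^2(\mathbb R^d)$ be nonzero with spectrum in $\Lambda+[0,1]^d$. Then, for every $\varepsilon>0$,
$$
\big|\{x\in[-T,T]^d:\ |F(x)|\le e^{-\varepsilon|x|}\}\big|=o(T^d)\qquad(T\to\infty).
$$
In particular, $F$ cannot vanish on a set of positive upper density.

### Method

Write $F(x)=\sum_\lambda f_\lambda(x)e(\lambda\cdot x)$ with band-limited coefficients $f=(f_\lambda)$. From Nazarov's periodic proof ([N]; see also [NNS]) we borrow three ideas: small shifts, a Hilbert–Schmidt estimate, and repeated enlargement of the set where $F$ is small. His proof uses the fact that a space of Zygmund series that are small on a given set has bounded dimension. With variable coefficients, a substitute is needed.

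The substitute is Proposition 3.1. It counts dimensions per unit volume, in the spirit of Landau [L], on a cube of large side $P$, with "small" meaning exponentially small in $P$. Sections 4 and 5 deduce that if $F$ is small on a fixed proportion of such a cube, then the whole vector $f$ is small on a cube of comparable size. By Jensen's inequality, this can happen at only boundedly many dyadic scales.

## 2. Preliminaries

In Sections 2–5, $\Lambda$ is a **finite** $N$-Zygmund set. No constant depends on its cardinality. The symbol $C_d$ denotes constants depending only on $d$. We write $\langle h\rangle_W=|W|^{-1}\int_Wh$, we write $sW$ for the concentric dilate of a cube $W$, and we put $\operatorname{sinc}s=\sin(\pi s)/(\pi s)$.

Suppose $u$ takes values in a Hilbert space, $|u|\le1$ on $\mathbb R^d$, and $u$ has spectrum in $[-\sigma,\sigma]^d$. Then $u$ is entire and satisfies the classical Bernstein bounds
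$$
|u(x+iy)|\le e^{2\pi\sigma\sqrt d\,|y|},\qquad|\partial^ju(x)|\le(2\pi\sigma)^{|j|}\qquad(x,y\in\mathbb R^d). \tag{2.1}
$$

Let $\mathcal B$ be the class of functions $u:\mathbb R^d\to\ell^2(\Lambda)$ with $|u|\le1$ and spectrum in $[-1,1]^d$. For any $\ell^2(\Lambda)$-valued function $u$ put
$$
\mathcal Su(x)=\sum_{\lambda\in\Lambda}u_\lambda(x)e(\lambda\cdot x).
$$
For $S\subset\Lambda$, let $u_S$ be $u$ with the coordinates outside $S$ replaced by zero.

**Lemma 2.1.** Let $u\in\mathcal B$, let $Q$ be a cube of side between $1$ and $2$, and let $W$ be a cube of side at least $1$. Then, with $C=C(d,N)$,
$$
\|\mathcal Su\|_{L^4(Q)}\le C,\qquad\langle|\mathcal Su|^2\rangle_W\le C\langle|u|^2\rangle_W^{1/2}\le C.
$$

*Proof.* Suppose each unit cube contains at most $N$ members of a finite family $(\xi_k)$. Then
$$
\int_Q\Big|\sum c_ke(\xi_k\cdot x)\Big|^2dx\le C_dN\sum|c_k|^2.
$$
To see this, majorise $1_Q$ by a nonnegative Schwartz function with spectrum in $[-\frac12,\frac12]^d$ and expand the square. Applying this bound to
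$$
\Big|\sum a_\lambda e(\lambda\cdot x)\Big|^2-|a|^2=\sum_{\lambda\ne\mu}a_\lambda\overline{a_\mu}\,e((\lambda-\mu)\cdot x)
$$
gives $\|\sum a_\lambda e(\lambda\cdot x)\|_{L^4(Q)}\le C|a|$.

By the Sobolev embedding in the variable $y$, for $x\in Q$,
$$
|\mathcal Su(x)|^2\le C_d\sum_{|j|\le d}\int_Q\Big|\sum_\lambda\partial^ju_\lambda(y)e(\lambda\cdot x)\Big|^2dy.
$$
Take $L^2(Q)$ norms in $x$. Minkowski's inequality, Sobolev interpolation and (2.1) give
$$
\|\mathcal Su\|_{L^4(Q)}^2\le C\|u\|_{H^d(Q)}^2\le C\|u\|_{L^2(Q)}\|u\|_{H^{2d}(Q)}\le C\|u\|_{L^2(Q)}.
$$
This proves the first claim. For the second, partition $W$ into such cubes $Q$ and use Cauchy–Schwarz. ∎

**Lemma 2.2.** There is $C_1=C_1(d)\ge1$ with the following property. Let $\sigma\ge1$, and let $u$ be a function with values in a finite-dimensional Hilbert space, with $|u|\le1$ and spectrum in $[-\sigma,\sigma]^d$. Let $W$ be a cube of side $P\ge1$ with $\sup_W|u|\ge e^{-\sigma P}$. Then:

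(a) $\langle\log(1/|u|)\rangle_W\le C_1\sigma P$.

(b) For every unit vector $\omega\in\mathbb R^d$ and every $s>0$,
$$
\Big|\Big\{x\in W:\ \max_{\zeta\in\mathbb C,\,|\zeta|\le1}|u(x+\zeta\omega)|>e^s|u(x)|\Big\}\Big|\le\frac{C_1\sigma}s|W|.
$$

*Proof.* We start in one variable. Let $L\ge1$, let $v\le0$ be subharmonic in $|z|<8L$, and suppose $m=-v(0)<\infty$. We claim that, with absolute constants,
$$
\int_{-L}^L|v|\le CLm,\qquad\Big|\Big\{x\in[-L,L]:\max_{|\zeta|\le1}v(x+\zeta)>v(x)+s\Big\}\Big|\le\frac{Cm}s. \tag{2.2}
$$

Let $\nu$ be the Riesz measure of $v$ restricted to $|w|<4L$. By the Riesz representation in $|z|<8L$, the function $-v$ is the Green potential of $\nu$ plus a nonnegative function that is harmonic in $|z|<4L$. Evaluating at $0$ and using Harnack's inequality, we get $\|\nu\|\le m/\log2$ and
$$
v(z)=\int\log\frac{|z-w|}L\,d\nu(w)+h(z),\qquad|h|+L|\nabla h|\le Cm\quad\text{on }|z|\le2L.
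$$
The first bound in (2.2) follows.

For the second, put $w^*=\operatorname{Re}w-i(|\operatorname{Im}w|+2)$. Then $|z-w|\le|z-w^*|$ whenever $|\operatorname{Im}z|\le1$. Also $\log|1+a|\le\operatorname{Re}a+|a|^2/2$ for all $a\in\mathbb C$. Hence, for $x\in[-L,L]$ and $|\zeta|\le1$,
$$
v(x+\zeta)-v(x)\le\frac{Cm}L+\int\Big(\log\frac{|x-w^*|}{|x-w|}+\frac1{2|x-w^*|^2}\Big)d\nu(w)+\Big|\int\frac{d\nu(w)}{x-w^*}\Big|.
$$
The expression in parentheses is nonnegative, and its integral over $x\in\mathbb R$ is at most $2\pi+\pi/4$. The imaginary part of the last integral has $L^1(\mathbb R)$ norm $\pi\|\nu\|$. Its real part is, up to sign, the Hilbert transform of its imaginary part. Chebyshev's inequality and the weak $(1,1)$ bound for the Hilbert transform now give (2.2).

Take $L=3\sqrt dP$. For $x_0\in3W$, (2.1) shows that (2.2) applies to
$$
v(z)=\log|u(x_0+z\omega)|-48\pi d\sigma P,\qquad m=m(x_0)=48\pi d\sigma P+\log(1/|u(x_0)|).
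$$
Choose $x_0\in\overline W$ with $|u(x_0)|\ge e^{-\sigma P}$, and integrate the first bound of (2.2) in polar coordinates about $x_0$. This gives $\int_{3W}\log(1/|u|)\le C_d\sigma P|W|$, which proves (a).

A line parallel to $\omega$ that meets $W$ meets $3W$ in a segment $I$ of length at least $P$. By (2.2), it meets the set in (b) in length at most
$$
Cs^{-1}\inf_Im\le C(sP)^{-1}\int_Im.
$$
Integrating over these lines and using $\int_{3W}m\le C_d\sigma P|W|$ proves (b). ∎

We use the **Turán–Nazarov inequality** [N, Theorem 1.5]: if $q(s)=\sum_{k=1}^nc_ke(\xi_ks)$ with real $\xi_k$, and $X$ is a subset of positive measure of an interval $I$, then
$$
\sup_I|q|\le(C|I|/|X|)^{n-1}\sup_X|q| \tag{2.3}
$$
with an absolute constant $C$. It also holds, with $n=Rm$, for $q(s)=\sum_{i=1}^Rq_i(s)e(\xi_is)$ where the $q_i$ are polynomials of degree less than $m$. Indeed, replace $s$ by $(e^{i\epsilon s}-1)/(i\epsilon)$ in each $q_i$ and let $\epsilon\to0$.

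The next lemma is a variant of an argument of Kovrizhkin [K1].

**Lemma 2.3.** For $R\in\mathbb N$ and $\delta\in(0,1)$ there is $L=L(d,R,\delta)$ with the following property. Let $J\subset\mathbb R^d$ be a cube of side $\ell$. Let $G(x)=\sum_{i=1}^Rh_i(x)e(\xi_i\cdot x)$, where $\xi_i\in\mathbb R^d$ and the $h_i$ are entire and bounded by $M$ on $\{z\in\mathbb C^d:\operatorname{dist}(z,J)\le L\ell\}$. If $0<\eta\le M$ and $|G|\le\eta$ on a subset of $J$ of measure at least $\delta|J|$, then
$$
\sup_J|G|\le L\eta^{3/4}M^{1/4}.
$$

*Proof.* Fix $x\in J$. By polar coordinates, there is a unit vector $\omega$ such that $|G(x+s\omega)|\le\eta$ on a proportion at least $\delta/C_d$ of the interval $I=[0,\sqrt d\,\ell]$. Put $a=\max(2,CC_d/\delta)^R$, with $C$ from (2.3), and $L=\max(\sqrt d\,a^4,3Ra)$. Let $m\ge1$ be the least integer with $Ma^{-4m}\le\eta$. Then $a^m\le a(M/\eta)^{1/4}$.

In $G(x+s\omega)$, replace each $h_i(x+s\omega)$ by its Taylor polynomial of degree $m-1$ at $s=0$, and call the result $q(s)$. By Cauchy's estimates, the error on $I$ is at most $2RMa^{-4m}\le2R\eta$. By (2.3),
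$$
|G(x)|=|q(0)|\le a^m(2R+1)\eta\le L\eta^{3/4}M^{1/4}.\qquad∎
$$

## 3. The dimension count

Put $C_2=8C_1+1$. The next proposition says that if many coefficient vectors are linearly independent at a single point, even exponentially weakly, then the corresponding sums cannot all be very small on a large set.

**Proposition 3.1.** For $\alpha\in(0,1)$ there are $r\in\mathbb N$ and $K,P_1\ge1$, depending only on $d,N,\alpha$, with the following property. Let $g_1,\dots,g_r\in\mathcal B$, and let $W$ be a cube of side $P\ge P_1$. Suppose that for some $x_*\in W$,
$$
\Big|\sum_ka_kg_k(x_*)\Big|\ge e^{-C_2P}|a|\qquad\text{for all }a\in\mathbb C^r. \tag{3.1}
$$
Then the set $H=\{x\in W:\max_k|\mathcal Sg_k(x)|\le e^{-KP}\}$ satisfies $|H|<\alpha|W|$.

*Proof.* **Parameters.** Put $\epsilon=\alpha/10$ and $K=(2C_1C_2+1)/\epsilon$. Define $\theta>0$ by $(1+4\theta)^d=1+\epsilon$, and put $b_0=3K/\theta$. Choose $b_1\ge1$ so large that $b=b_0+b_1+1$ satisfies
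$$
(2b_1-1)^d\ge(1-\epsilon)(2b)^d.
$$
These numbers depend only on $d$ and $\alpha$. Now fix an integer
$$
r>4N(5b)^d/\alpha^2. \tag{3.2}
$$
Finally, $P$ is large in terms of all these quantities. Suppose that $|H|\ge\alpha|W|$.

**Step 1: the Gram determinant.** Define the $r\times r$ matrix $\Gamma(x)$ by $(\Gamma(x)a,a)=|\sum a_kg_k(x)|^2$, so that $0\le\Gamma\le rI$. The function $u=g_1\wedge\dots\wedge g_r$ has spectrum in $[-r,r]^d$, and $|u|^2=\det\Gamma\le1$. By (3.1), $|u(x_*)|\ge e^{-C_2rP}$. Lemma 2.2(a) with $\sigma=C_2r$ gives
$$
\langle\log\det\Gamma\rangle_W\ge-2C_1C_2rP. \tag{3.3}
$$
In particular, $\Gamma$ is positive definite almost everywhere, and $\log\Gamma$ is integrable on $W$.

**Step 2: most combinations are not too small.** Let $\mathcal T\subset L^2(W;\mathbb C^r)$ be the space of trigonometric polynomials with frequencies in $P^{-1}\mathbb Z^d\cap[-b_1,b_1]^d$. If $n$ is the number of these frequencies, then $\dim\mathcal T=rn$ and
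$$
(1-\epsilon)(2b)^d|W|\le n\le(2b)^d|W|.
$$
Let $a^{(i)}$ be an orthonormal eigenbasis for the form $\int_W(\Gamma a,a)$ on $\mathcal T$, with eigenvalues $s_i\in(0,r]$. By the spectral theorem and Jensen's inequality,
$$
\log s_i\ge\int_W\big((\log\Gamma)a^{(i)},a^{(i)}\big).
$$
The sum of the right sides is a trace on $\mathcal T$, so it can be computed in the basis of exponentials times coordinate vectors. With (3.3), this gives
$$
\sum_i\log s_i\ge n\langle\log\det\Gamma\rangle_W\ge-2C_1C_2rnP.
$$
We may assume $P\ge\log r$, so that $\log s_i\le P$. By the choice of $K$, at most $\epsilon rn$ eigenvalues are smaller than $e^{-KP}$. Hence there is a subspace $\mathcal T_0\subset\mathcal T$ of dimension at least $(1-\epsilon)rn$ on which
$$
\int_W\Big|\sum_ka_k(x)g_k(x)\Big|^2dx\ge e^{-KP}\int_W|a|^2. \tag{3.4}
$$

**Step 3: localisation.** Let $m=\lceil2KP\rceil$, and let $\rho$ be the probability density proportional to $\prod_j\operatorname{sinc}^{2m}(x_j/(\theta P))$. Its spectrum lies in $[-b_0,b_0]^d$. Its mass outside $[-\theta P,\theta P]^d$ is at most $C_d\sqrt m\,\pi^{-2m}\le e^{-3KP}$. Put $\phi=\rho*1_{(1+2\theta)W}$ and $W^+=(1+4\theta)W$. For large $P$,
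$$
0\le\phi\le1,\qquad\phi\ge\tfrac12\ \text{on }W,\qquad\int_{\mathbb R^d\setminus W^+}\phi^2\le e^{-2KP}.
$$

Let $\mathcal H$ be the space of functions in $L^2(\mathbb R^d;\ell^2(\Lambda))$ with spectrum in $[-b,b]^d$. Set
$$
V=\Big\{\phi\sum_ka_kg_k:\ a\in\mathcal T_0\Big\}\subset\mathcal H,\qquad Z=r(2b)^d|W|.
$$
By (3.4), $\dim V=\dim\mathcal T_0$. Thus $(1-\epsilon)^2Z\le\dim V\le Z$.

Suppose $v=\phi\sum a_kg_k\in V$ has norm $1$. Then (3.4) gives $\int_W|a|^2\le4e^{KP}$, and therefore
$$
\sup_{\mathbb R^d}|a|^2\le\frac n{|W|}\int_W|a|^2\le4(2b)^de^{KP}.
$$
Also $\mathcal Sv=\phi\sum a_k\,\mathcal Sg_k$. So, for large $P$,
$$
\int_{\mathbb R^d\setminus W^+}|v|^2\le4r(2b)^de^{-KP}\le\epsilon,\qquad\int_H|\mathcal Sv|^2\le4re^{-KP}\le\epsilon. \tag{3.5}
$$

**Step 4: $V$ has mass on $H$.** Let $(v_i)$ be an orthonormal basis of $V$. For each $x$, the evaluation map $v\mapsto v(x)$ on $V$ has norm at most $(2b)^{d/2}$. Its rank is at most $r$, because $v(x)$ lies in the span of the vectors $g_k(x)$. Computing its Hilbert–Schmidt norm gives
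$$
\sum_i|v_i(x)|^2\le r(2b)^d\qquad(x\in\mathbb R^d).
$$
Since $|W^+\setminus H|\le(1+\epsilon-\alpha)|W|$, the first bound in (3.5) yields
$$
\sum_i\int_H|v_i|^2\ge(1-\epsilon)^3Z-(1+\epsilon-\alpha)Z\ge(\alpha-4\epsilon)Z.
$$
Together with the second bound in (3.5), this gives
$$
\sum_i\int_H\big(|v_i|^2-|\mathcal Sv_i|^2\big)\ge(\alpha-5\epsilon)Z=\frac{\alpha Z}2. \tag{3.6}
$$

**Step 5: lacunarity.** Let $T$ be the self-adjoint operator on $\mathcal H$ with quadratic form
$$
(Tv,v)=\int_H\big(|\mathcal Sv|^2-|v|^2\big)=\sum_{\lambda\ne\mu}\int_Hv_\lambda\overline{v_\mu}\,e((\lambda-\mu)\cdot x)\,dx.
$$
On the Fourier side, its kernel is $\widehat{1_H}(\mu-\lambda+\eta-\xi)$ for $\lambda\ne\mu$ and $\xi,\eta\in[-b,b]^d$, and it is zero for $\lambda=\mu$. By (1.1), the cubes $\mu-\lambda+[-2b,2b]^d$ with $\lambda\ne\mu$ cover each point at most $N(5b)^d$ times. By Plancherel's theorem,
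$$
\|T\|_{HS}^2\le(2b)^dN(5b)^d|H|\le N(5b)^dZ/r.
$$
So the left side of (3.6) is at most
$$
(\dim V)^{1/2}\|T\|_{HS}\le Z\big(N(5b)^d/r\big)^{1/2}.
$$
By (3.2), this is less than $\alpha Z/2$, a contradiction. ∎

## 4. Small shifts concentrate the spectrum

A *$\tau$-cell* is a set of the form $\Lambda\cap\tau^{-1}(k+[0,1)^d)$ with $k\in\mathbb Z^d$.

**Proposition 4.1.** Let $\alpha,r,K,P_1$ be as in Proposition 3.1. There are $R\in\mathbb N$ and $\tau_0\in(0,1)$, depending only on $d,N,\alpha$, with the following property. Let $f\in\mathcal B$ and $F=\mathcal Sf$. Let $W$ be a cube of side $P\ge P_1$, and let $0<\tau\le\tau_0$. Suppose that
$$
\big|\{x\in W:\max_k|F(x+t_k)|\le e^{-KP}\}\big|\ge\alpha|W|\quad\text{for all }t_1,\dots,t_r\in[0,\tau]^d. \tag{4.1}
$$
Then there is a union $\Lambda_0$ of fewer than $R$ $\tau$-cells such that
$$
\langle|f_{\Lambda\setminus\Lambda_0}|^2\rangle_W\le2Re^{-2P}.
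$$

*Proof.* The values of $R$ and $\tau_0$ are specified below. Suppose the conclusion fails.

Call $\langle|f_S|^2\rangle_W$ the *mass* of $S\subset\Lambda$; it is additive in $S$. Either at least $R$ cells have mass at least $e^{-2P}$, or the cells of smaller mass have total mass above $2Re^{-2P}$. In the second case we can collect them greedily into $R$ groups, each of mass in $[e^{-2P},2e^{-2P})$. In both cases there are disjoint unions of cells $S_1,\dots,S_R$, each of mass at least $e^{-2P}$. Lemma 2.2 applies with $\sigma=1$ to each $f^i:=f_{S_i}$.

Let $U_t$ be the unitary operator on $\ell^2(\Lambda)$ that multiplies the coordinate $\lambda$ by $e(\lambda\cdot t)$. Choose $x\in W$ and $t_1,\dots,t_r\in[0,\tau]^d$ uniformly and independently. We exclude three events, each of probability at most $1/4$.

**(i) Lower bounds.** Let $I=\{i:|f^i(x)|\ge e^{-8C_1P}\}$. By Lemma 2.2(a), each $i$ lies outside $I$ with probability at most $1/8$. Hence $\#I\ge R/2$ except with probability at most $1/4$.

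When $\#I\ge R/2$, let $\mathsf D$ be the diagonal operator equal to $(\#I)^{-1/2}|f^i(x)|^{-1}$ on $S_i$ for $i\in I$, and to $0$ elsewhere. Then $\|\mathsf D\|\le e^{8C_1P}$. The vector $w=\mathsf Df(x)$ has norm $1$, and the sum of $|w_\lambda|^2$ over any one cell is at most $2/R$.

**(ii) Near orthogonality.** Condition on such an $x$. For $k\ne l$, summing cell by cell gives
$$
\mathbb E\,|(U_{t_k}w,U_{t_l}w)|^2=\sum_{\lambda,\mu}|w_\lambda|^2|w_\mu|^2\prod_{j=1}^d\operatorname{sinc}^2\big(\tau(\lambda_j-\mu_j)\big)\le\frac{C_d}R.
$$
Take $R=\lceil16C_dr^2\rceil$. Except with probability at most $1/4$, the Gram matrix of the vectors $U_{t_k}w$ is within $1/2$ of the identity in Hilbert–Schmidt norm. In that case
$$
\Big|\sum_ka_kU_{t_k}w\Big|\ge\frac{|a|}{\sqrt2}\qquad(a\in\mathbb C^r). \tag{4.2}
$$

**(iii) Slow variation.** Take $s=4C_1rR$ and $\tau_0=e^{-s}/(10\sqrt{dr})$. Condition on the $t_k$ and apply Lemma 2.2(b) with $\omega=t_k/|t_k|$. By the Schwarz lemma, except with probability at most $1/4$, we have for all $i$ and $k$
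$$
|f^i(x+t_k)-f^i(x)|\le2e^s|t_k|\,|f^i(x)|\le\frac{|f^i(x)|}{5\sqrt r}. \tag{4.3}
$$

Fix $x,t_1,\dots,t_r$ outside the three exceptional events, and put $g_k(y)=U_{t_k}f(y+t_k)$. Then $g_k\in\mathcal B$ and $\mathcal Sg_k(y)=F(y+t_k)$. Since $\mathsf D$ commutes with $U_t$, (4.3) gives $|\mathsf Dg_k(x)-U_{t_k}w|\le1/(5\sqrt r)$. By (4.2),
$$
\Big|\sum_ka_kg_k(x)\Big|\ge e^{-8C_1P}\Big(\frac1{\sqrt2}-\frac15\Big)|a|\ge e^{-C_2P}|a|.
$$
Proposition 3.1 now contradicts (4.1). ∎

## 5. Spreading of smallness

**Lemma 5.1.** For $\gamma\in(0,1]$ there are $K,P_2\ge1$ and $\delta,c>0$, depending only on $d,N,\gamma$, with the following property. Let $f\in\mathcal B$ and $F=\mathcal Sf$, and let $W$ be a cube of side $P\ge P_2$. Suppose that
$$
X=\{x\in W:|F(x)|\le e^{-KP}\}
$$
has measure at least $\gamma|W|$. Then at least one of the following holds.

1. There is a cube $J\subset W$ of side at least $cP$ with $\int_J|F|^2\le e^{-P/5}$.
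2. $|\{x\in W:|F(x)|\le e^{-P/10}\}|\ge|X|+\frac\delta2|W|$.

*Proof.* Take $r,K,R,\tau_0$ from Propositions 3.1 and 4.1 with $\alpha=\gamma/2$, and put $\delta=\gamma/(2r)$. In this proof, the constants $C$ and the terms $o(1)$ as $P\to\infty$ depend only on $d,N,\gamma$. In particular, they are uniform in the scale $\tau$ chosen next.

**Step 1: the scale.** The function
$$
\Omega(\tau)=\max_{t\in[0,\tau]^d}|X\setminus(X-t)|
$$
is continuous and vanishes at $0$. If $\Omega(\tau_0)\le\delta|W|$, put $\tau=\tau_0$. Otherwise choose $\tau\in(0,\tau_0)$ with $\Omega(\tau)=\delta|W|$.

For all $t_1,\dots,t_r\in[0,\tau]^d$ we have
$$
\Big|X\cap\bigcap_k(X-t_k)\Big|\ge(\gamma-r\delta)|W|=\alpha|W|.
$$
So Proposition 4.1 applies. Write $F=G+G'$, where $G=\mathcal Sf_{\Lambda_0}$. By Lemma 2.1,
$$
\langle|G'|^2\rangle_W\le Ce^{-P}. \tag{5.1}
$$

**Step 2: the amplitudes of $G$.** Let $\Lambda_i=\Lambda\cap(\xi_i+[0,1/\tau)^d)$, $i\ge1$, be the cells that make up $\Lambda_0$. Then $G(x)=\sum_ih_i(x)e(\xi_i\cdot x)$, where
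$$
h_i(z)=\sum_{\lambda\in\Lambda_i}f_\lambda(z)e((\lambda-\xi_i)\cdot z).
$$
For fixed $y\in\mathbb R^d$ we have $|h_i(x+iy)|=|\mathcal Su(x)|$, where
$$
u_\lambda(x)=1_{\Lambda_i}(\lambda)\,f_\lambda(x+iy)\,e^{-2\pi(\lambda-\xi_i)\cdot y}.
$$
This $u$ has spectrum in $[-1,1]^d$. By (2.1) and $\tau\le1$, it satisfies $|u|\le e^{4\pi\sqrt d|y|/\tau}$. Put $\rho=\tau P/(64\pi\sqrt d)$. Lemma 2.1 gives
$$
\int_{3W}|h_i(x+iy)|^2dx\le Ce^{P/4}|W|\qquad(|y|\le2\rho).
$$

Let $M(x)=\max_i\sup\{|h_i(z)|:z\in\mathbb C^d,\ |z-x|\le\rho\}$. By the sub-mean-value inequality, $M(x)^2$ is at most $C_d\rho^{-2d}\sum_i\int_{|z-x|\le2\rho}|h_i|^2$. Integrating over $x\in W$ and using $2\rho\le P$, we obtain
$$
\langle M^2\rangle_W\le Ce^{P/4}. \tag{5.2}
$$

Let $X'$ be the set of $x\in X$ with $|G'(x)|\le e^{-P/4}$ and $M(x)\le e^{P/4}$. By (5.1) and (5.2), $|X\setminus X'|=o(1)|W|$. On $X'$ we have $|G|\le2e^{-P/4}$.

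**Step 3: filling cubes.** Let $L=L(d,R,\delta/8)$ be given by Lemma 2.3. Partition $W$ into congruent cubes $J$ whose side $\ell$ satisfies
$$
\frac{\rho}{2(L+\sqrt d)}\le\ell\le\frac\rho{L+\sqrt d}.
$$
Thus $\ell\ge c\tau P$ with $c=c(d,N,\gamma)>0$. Let $Y$ be the union of those $J$ for which $|X'\cap J|\ge\frac\delta8|J|$. Then
$$
|X\setminus Y|\le(\delta/8+o(1))|W|, \tag{5.3}
$$
so $Y$ is nonempty for large $P$.

Each cube of $Y$ contains a point of $X'$. Hence $|h_i|\le e^{P/4}$ on its complex $L\ell$-neighbourhood, and Lemma 2.3 gives $|G|\le2Le^{-P/8}$ on $Y$. Combining this with (5.1), we get, for large $P$,
$$
\int_Y|F|^2\le C|W|e^{-P/4}\le e^{-P/5}. \tag{5.4}
$$
If $\tau=\tau_0$, any cube of $Y$ gives alternative 1, with $c\tau_0$ in place of $c$.

**Step 4: the gain in measure.** Suppose $\tau<\tau_0$. Choose $t\in[0,\tau]^d$ with $|X\setminus(X-t)|=\delta|W|$. Since $Y$ is a union of cubes of side $\ell\ge c\tau P$,
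$$
|Y\setminus(Y-t)|\le\frac{d\tau}\ell|W|=o(1)|W|.
$$
If $x\in X$ and $x+t\notin X$, then $x\in X\setminus Y$, or $x\in Y\setminus(Y-t)$, or $x+t\in Y\setminus X$. By (5.3), it follows that $|Y\setminus X|\ge(7\delta/8-o(1))|W|$. Using (5.3) again,
$$
|Y|\ge|X|+(3\delta/4-o(1))|W|.
$$
By (5.4), $|F|\le e^{-P/10}$ on $Y$ outside a set of measure at most $1$. This gives alternative 2 for large $P$. ∎

Call $f\in\mathcal B$ *$\kappa$-separated* if the spectra of the functions $f_\lambda(x)e(\lambda\cdot x)$ are at mutual $\ell^\infty$-distance at least $\kappa$.

**Proposition 5.2.** For $\gamma,\kappa\in(0,1]$ there are $\beta>0$ and $P_0\ge1$, depending only on $d,N,\gamma,\kappa$, with the following property. Let $f\in\mathcal B$ be $\kappa$-separated, and let $W$ be a cube of side $P\ge P_0$. If $|\mathcal Sf|\le e^{-P}$ on a subset of $W$ of measure at least $\gamma|W|$, then $|f|\le e^{-\beta P}$ on some cube of side $\beta P$ contained in $W$.

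*Proof.* Let $F=\mathcal Sf$. Take the constants of Lemma 5.1, and put $q=\lceil10K\rceil$ and $n=\lceil2/\delta\rceil$.

Suppose that $|F|\le e^{-P'/10}$ on a proportion $\gamma'\ge\gamma$ of a cube of side $P'\ge qP_2$. Split this cube into $q^d$ cubes of side $P''=P'/q$. On one of them, $|F|\le e^{-KP''}$ on a proportion at least $\gamma'$. Apply Lemma 5.1 to that cube. Either alternative 1 holds, or $|F|\le e^{-P''/10}$ on a proportion at least $\gamma'+\delta/2$ of it, and we can repeat.

Start from $W$, with $P\ge q^nP_2$. A proportion cannot exceed $1$, so alternative 1 occurs within $n$ rounds. With $\beta_1=q^{-n}\min(c,1/5)$, we obtain a cube $J\subset W$ of side at least $\beta_1P$ such that
$$
\int_J|F|^2\le e^{-\beta_1P}.
$$

It remains to pass from $F$ to $f$. Put $h=\beta_1P/4$ and $m=\lfloor\kappa h/2\rfloor$; both are at least $1$ for large $P$. The function $\psi(y)=\prod_j\operatorname{sinc}^m(y_j/h)$ has spectrum in $[-\kappa/4,\kappa/4]^d$, and $\psi(0)=1$. For fixed $x$, the functions $y\mapsto\psi(y-x)f_\lambda(y)e(\lambda\cdot y)$ have disjoint spectra, each of measure at most $4^d$. By Cauchy–Schwarz and Plancherel,
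$$
|f(x)|^2\le4^d\int|\psi(y)F(x+y)|^2dy.
$$

Let $x\in\frac12J$, and split the integral over the cubes $2hk+[-h,h]^d$, $k\in\mathbb Z^d$. The term $k=0$ is at most $e^{-\beta_1P}$. On any other cube, $|\psi|^2\le\prod_{j:k_j\ne0}(\pi|k_j|)^{-2m}$, and the integral of $|F(x+\cdot)|^2$ is at most $Ch^d$ by Lemma 2.1. Therefore
$$
|f(x)|^2\le C\big(e^{-\beta_1P}+h^d\pi^{-2m}\big)\qquad(x\in\tfrac12J).
$$
Since $m\ge\kappa\beta_1P/8-1$, the claim follows for small $\beta$ and large $P_0$. ∎

## 6. Proofs of the theorems

**Lemma 6.1.** Let $f$ be a Hilbert-space-valued function with spectrum in $[-1,1]^d$ and $\sup|f|=|f(0)|=1$. Then
$$
\int_{|x|\ge1}\frac{\log(1/|f(x)|)}{|x|^{d+1}}\,dx\le C_d. \tag{6.1}
$$

*Proof.* For a unit vector $\omega\in\mathbb R^d$, put $h(z)=(f(z\omega),f(0))\,e(\sqrt d\,z)$. By (2.1), $|h|\le1$ in the upper half-plane and $|h|\le C_d$ in the unit disc. Since $h(0)=1$, there is $y=y(d)\in(0,1)$ with $|h(iy)|\ge1/2$. The Poisson–Jensen inequality gives
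$$
\frac1\pi\int_{\mathbb R}\frac{y\log(1/|h(s)|)}{s^2+y^2}\,ds\le\log2.
$$
Now use $|h(s)|\le|f(s\omega)|\le1$ and integrate over $\omega$. ∎

**Separating the spectrum.** Let $\Lambda$ be $N$-Zygmund, possibly infinite. Join distinct points $\lambda,\mu\in\Lambda$ if $|\lambda-\mu|_\infty\le5$. By (1.1), this graph has at most $10^dN$ edges in total. So each connected component $S$ has $\ell^\infty$-diameter at most $5\cdot10^dN$. The sets $S+[-2,2]^d$ are at mutual $\ell^\infty$-distance at least $1$.

Put $D=5\cdot10^dN+2$. Choose one point from each component and divide it by $D$. The resulting set $\Lambda'$ is $D^dN$-Zygmund. If $G\in L^2$ has spectrum in $\Lambda+[-2,2]^d$, then splitting $\widehat G$ according to the components gives
$$
G(x/D)=\sum_{\lambda\in\Lambda'}f_\lambda(x)e(\lambda\cdot x). \tag{6.2}
$$
Here $f\in L^2(\mathbb R^d;\ell^2(\Lambda'))$ has spectrum in $[-1,1]^d$, and the spectra of the summands are $1/D$-separated.

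The function $|f|$ is continuous and tends to $0$ at infinity. If $G\ne0$, we can therefore translate $G$ and multiply it by a constant so that
$$
\sup|f|=|f(0)|=1. \tag{6.3}
$$
Below, Lemma 2.1 and Proposition 5.2 are applied to finite subsets of $\Lambda'$, with $D^dN$ in place of $N$ and with $\kappa=1/D$.

### Proof of Theorem 1

By (1.1), $\Lambda$ is locally finite. Convolving $F$ with a Schwartz approximate identity of compact spectrum, we may assume that $\Lambda$ is finite and that $F$ and all its derivatives are bounded.

We claim that there is $A'=A'(d,N,\gamma)$ such that
$$
\|G\|_{L^4(Q)}\le e^{A'(1+\Delta)}\|G\|_{L^p(E)} \tag{6.4}
$$
for every unit cube $Q$ and every Schwartz function $G$ with spectrum in $\Lambda+[-2,2]^d$.

Translates of $E$ are again $(\Delta,\gamma)$-thick, so we may assume (6.2) and (6.3). By Lemma 2.1, the left side of (6.4) is then at most $C(d,N)$. It remains to bound $\|\mathcal Sf\|_{L^p(E')}$ from below, where $E'=\{Dx:x\in E\}$ is $(D\Delta,\gamma)$-thick.

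Take $\beta$ and $P_0$ from Proposition 5.2, with $\gamma/2$ in place of $\gamma$. Fix an integer $n>C_d(2\sqrt d/\beta)^{d+1}$, with $C_d$ from (6.1). Let $P_*$ be the least integer multiple of $D\Delta$ with $P_*\ge P_0$, so that $P_*\le P_0+D\Delta$. The cubes
$$
W_j=[2^jP_*,2^{j+1}P_*]^d,\qquad0\le j<n,
$$
have disjoint interiors, and $|E'\cap W_j|\ge\gamma|W_j|$.

Suppose that
$$
\|\mathcal Sf\|_{L^p(E')}\le\tfrac\gamma2\,e^{-2^nP_*}. \tag{6.5}
$$
By Chebyshev's inequality, $|\mathcal Sf|\le e^{-2^nP_*}$ on $E'$ outside a set of measure at most $\gamma/2$. Hence Proposition 5.2 applies to every $W_j$. It shows that each $W_j$ contributes at least $(\beta/(2\sqrt d))^{d+1}$ to the integral in (6.1). The integrand is nonnegative, so this contradicts the choice of $n$.

Thus (6.5) is false. Since $n$, $P_0$ and $D$ depend only on $d,N,\gamma$, this proves (6.4).

Fix a Schwartz function $\chi$ with spectrum in $[-1,1]^d$ and $|\chi|\ge1$ on $[0,1]^d$. Apply (6.4) to $G=\chi(\cdot-y)F$ and $Q=y+[0,1]^d$. Since $p\le4$,
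$$
\int_{y+[0,1]^d}|F|^p\le e^{pA'(1+\Delta)}\int_E|\chi(x-y)|^p|F(x)|^p\,dx.
$$
Integrating over $y\in\mathbb R^d$ gives $\|F\|_p\le\|\chi\|_p\,e^{A'(1+\Delta)}\|F\|_{L^p(E)}$. Since $\|\chi\|_p\le C_d$, the theorem follows. ∎

### Proof of Theorem 2

Suppose the conclusion fails. This failure is preserved by dilations, translations and multiplication by nonzero constants, after decreasing $\varepsilon$. So we may assume that $F=\mathcal Sf$, with $f$ as in (6.2) and (6.3). There are then $\varepsilon,\gamma>0$ and arbitrarily large $T$ such that $|F(x)|\le e^{-\varepsilon|x|}$ on a proportion at least $3\gamma$ of $[-T,T]^d$.

Choose $\theta>0$ with $(3\theta)^d\le\gamma$, and an integer $q\ge\max(1/\theta,4/(\varepsilon\theta))$. Split $[-T,T]^d$ into cubes of side $P=2T/q$. Those that meet the ball $|x|\le\theta T$ occupy a proportion at most $\gamma$. Hence there is a cube
$$
W\subset\{x:\theta T\le|x|\le\sqrt d\,T\}
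$$
of side $P$ such that $|F|\le e^{-2P}$ on a proportion at least $2\gamma$ of $W$.

As finite sets $S$ increase to $\Lambda'$, we have $\mathcal Sf_S\to F$ in $L^2$ and $f_S\to f$ uniformly. So for large $S$, $|\mathcal Sf_S|\le e^{-P}$ on a proportion at least $\gamma$ of $W$. If $T$ is large, Proposition 5.2 applies to $f_S$. Taking $S$ large enough, we get $|f|\le2e^{-\beta P}$ on a cube of side $\beta P$ in $W$.

Thus, for arbitrarily large $T$, the annulus $\theta T\le|x|\le\sqrt d\,T$ contributes at least a fixed positive amount to the integral in (6.1). Infinitely many of these annuli are pairwise disjoint, which contradicts Lemma 6.1. ∎

## 7. Sharpness

We give the examples for $d=1$. They extend to $\mathbb R^d$ by taking $\Lambda\times\{0\}$ and $E\times\mathbb R^{d-1}$, and multiplying by a fixed band-limited function of the other variables.

**The dependence on $\Delta$.** Exponential growth is needed already for one interval. Let $0<\gamma<1$ and let $m\ge2$ be an integer. The function $F(x)=e(x/2)\operatorname{sinc}^m(x/m)$ has spectrum in $[0,1]$. The set $E=\mathbb R\setminus[-m,m]$ is $(\Delta,\gamma)$-thick with $\Delta=2m/(1-\gamma)$. We have $\|F\|_p\ge c$, whereas $\|F\|_{L^p(E)}\le Cm\pi^{-m}$.

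**Proposition 7.1.** There are a $2$-Zygmund set $\Lambda\subset\mathbb N$ and a $(1,2/3)$-thick set $E$ such that, for every $4<p\le\infty$, the ratio $\|F\|_p/\|F\|_{L^p(E)}$ is unbounded over nonzero Schwartz functions $F$ with spectrum in $\Lambda+[0,1]$.

*Proof.* For an odd prime $q$, the Erdős–Turán set [ET]
$$
S_q=\{1+2qk+(k^2\bmod q):0\le k<q\}\subset[1,2q^2]
$$
has $q$ elements, and all its nonzero differences are distinct. Choose primes $q_j>2^{j^2}$ for $j\ge1$. Let $\Lambda=\bigcup_jM_jS_{q_j}$, where the integer $M_j\ge2$ exceeds four times every element of the earlier blocks.

Consider a positive difference whose larger element lies in block $j$. It has the form $M_j(s-s')$, or the form $M_js-\mu$ with $\mu$ in an earlier block, so that $0<\mu<M_j/4$. These numbers are all distinct, and they exceed every earlier difference. So all nonzero differences of $\Lambda$ are distinct integers, and $\Lambda$ is $2$-Zygmund.

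Put $G_j(x)=\sum_{s\in S_{q_j}}e(M_jsx)$. Then $\|G_j\|_{L^2[0,1]}^2=q_j$. Since $|\sum_{s\in S_q}e(sx)|\ge q/2$ for $|x|\le1/(12q^2)$, we also have $\|G_j\|_{L^p[0,1]}\ge cq_j^{1-2/p}$. By Chebyshev's inequality, the $1$-periodic set
$$
E=\{x:|G_j(x)|\le2^j\sqrt{q_j}\ \text{ for all }j\ge1\}
$$
is $(1,2/3)$-thick.

Fix a Schwartz function $\chi$ with spectrum in $[0,1]$ and $|\chi|\ge1$ on $[0,1]$. For $p>4$,
$$
\frac{\|\chi G_j\|_p}{\|\chi G_j\|_{L^p(E)}}\ge c\,2^{-j}q_j^{1/2-2/p}\longrightarrow\infty.\qquad∎
$$
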